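\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\hik}{\mathcal{H}}
\DeclareMathOperator{\area}{\mathtt{area}}
\DeclareMathOperator{\dinv}{\mathtt{dinv}}
\DeclareMathOperator{\inv}{\mathtt{inv}}
\DeclareMathOperator{\arm}{arm}
\DeclareMathOperator{\leg}{leg}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

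\title[Diagonal coinvariants for every slope]{Diagonal coinvariants for every slope, higher rank $(q,t)$-Catalan polynomials, and a hard Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a line in the plane we attach the monomial algebra spanned by the parking functions under that line, and we filter it by the powers of the ideal of symmetric polynomials. We prove that the bigraded Frobenius character of the associated graded ring is the generating function of parking functions by $\mathtt{area}$ and $\mathtt{dinv}$. For rational lines this realizes the Hikita polynomials and the higher rank $(q,t)$-Catalan polynomials in an explicit quotient of a polynomial ring. For slope one the ring is Haiman's space of diagonal harmonics. For every line it is a module over the diagonal coinvariants, and multiplication by $x_1+\dots+x_m$ has the hard Lefschetz property. It follows that the polynomials of the shuffle theorem for any line are Schur positive simultaneously in $X$ and in $(q,t)$, and that their Schur coefficients grow with the line.
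\end{abstract}

\maketitle

\section{Introduction}

The theory of $(q,t)$-Catalan numbers began with a ring. The \emph{diagonal coinvariant ring} $DR_m$ is the quotient of $\C[x_1,\dots,x_m,y_1,\dots,y_m]$ by the $S_m$-invariants of positive degree. Haiman \cite{Hai} showed that it has dimension $(m+1)^{m-1}$. The shuffle theorem, conjectured in \cite{HHLRU} and proved by Carlsson and Mellit \cite{CM}, writes its bigraded character as a sum over parking functions.

The combinatorial side of this statement has since been extended very far. Parking functions under a line of rational slope give the Hikita polynomials \cite{ALW,Hik} and the rational shuffle theorem \cite{GN,Mel}. Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS} treated arbitrary lines. Gonz\'alez, Simental and Vazirani \cite{GSV} introduced the \emph{higher rank $(q,t)$-Catalan polynomials} $C^{(r)}_{(m,n)}$, identified them with Hikita polynomials in $r$ variables, and conjectured that they are the characters of certain bigraded $\GL_r$-modules.

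The ring has not kept pace. For coprime $m,n$ there are modules coming from Cherednik algebras and affine Springer fibers, whose second grading is obtained from a Hodge or perverse filtration. An elementary polynomial model has been missing, and Gonz\'alez, Lentfer and Mularczyk \cite{GLM} recently pointed to this as the obstacle to extending the theory of diagonal harmonics to other slopes. In this paper we construct such a model for every line. It is defined from a monomial ideal, and we show that it has both the expected character and the $\GL_2$-symmetry of Haiman's ring.

\subsection{Parking function algebras}
Let $s>0$ be irrational, let $c\geq s$, and let $L$ be the line $\alpha+s\beta=c$ in the $(\alpha,\beta)$-plane. Put
\[
m=\lfloor c/s\rfloor,\qquad \lambda_i=\lfloor c-si\rfloor\quad(1\le i\le m).
\]
Thus $\lambda$ is the partition formed by the unit squares of the first quadrant under $L$. Rational slopes are reached by perturbation. For any positive integers $m,n$, let $L_{m,n}$ be the line with $c=n$ and $s$ slightly less than $n/m$. Its partition is $\lambda_i=\lfloor n(m-i)/m\rfloor$.

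\begin{definition}
The \emph{parking function algebra} of $L$ is
\[
P_L=\C[x_1,\dots,x_m]\Big/\Big(\ \prod_{i\in S}x_i^{\,\lambda_{|S|}+1}\ :\ \emptyset\ne S\subseteq\{1,\dots,m\}\Big).
\]
Let $\fa$ be the ideal generated by the power sums $p_j=x_1^j+\dots+x_m^j$, $j\ge1$. We set
\[
R_L=\bigoplus_{h\ge0}\fa^hP_L/\fa^{h+1}P_L,
\]
and write $R_L^{k,h}$ for the part of the $h$-th summand that has degree $k$ in the $x_i$.
\end{definition}

A monomial is nonzero in $P_L$ exactly when its exponents, sorted decreasingly, are bounded by $\lambda$. So the nonzero monomials are the parking functions under $L$. Monomial algebras of this kind were studied by Postnikov and Shapiro \cite{PS}. Since $p_1,\dots,p_m$ is a regular sequence, $R_L$ is a quotient of the polynomial ring $(\C[x]/\fa)[p_1,\dots,p_m]$ over the classical coinvariant algebra.

\subsection{The character}
Let $\hik_L(X;q,t)$ be the sum of $q^{\area}t^{\dinv}X^{\Upsilon}$ over semistandard parking functions under $L$; see \S\ref{ssec:paths}. For $L=L_{m,n}$ with $m,n$ coprime, this is the Hikita polynomial. Our main result says that $\dinv$ measures order of vanishing along the ideal of symmetric polynomials.

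\begin{theorem}[Thm.~\ref{thm:char}]\label{thm:A}
For every line $L$,
\[
\sum_{k,h}q^{|\lambda|-k}\,t^{h}\,\Frob\big(R_L^{k,h}\big)=\hik_L(X;q,t).
\]
In particular, for $L=L_{m,n}$ with $m,n$ coprime, the bigraded $\GL_r$-module $(R_L\otimes(\C^r)^{\otimes m})^{S_m}$ has character $C^{(r)}_{(m,n)}$.
\end{theorem}

\begin{example}
For $(m,n)=(3,2)$, the algebra $P_L$ has basis $1,x_1,x_2,x_3$, and $\fa P_L=\C p_1$. The character is $(q+t)s_3+s_{21}$. For $(m,n)=(3,5)$ we have $\lambda=(3,1,0)$. The invariants of $R_L$ have basis $1,p_1,p_1^2,p_1^3,p_1^4,p_2,p_1p_2$, and their character is $q^4+q^3t+q^2t^2+qt^3+t^4+q^2t+qt^2$.
\end{example}

\subsection{Diagonal harmonics}
The operators $x_i\partial_{x_i}$ preserve monomial ideals, and induce operators $y_i$ on $R_L$. Together with the $x_i$ they make $R_L$ a module over $DR_m$ (Proposition \ref{prop:ops}). At slope one we recover the space $DH_m$ of diagonal harmonics, which is the graded dual of $DR_m$.

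\begin{theorem}[Thm.~\ref{thm:harm}]\label{thm:B}
For $L=L_{m,m}$ there is an isomorphism of bigraded $S_m$-modules $R_L\cong DH_m\otimes\sgn$. It sends $1$ to the Vandermonde determinant and identifies $x_i$, $y_i$, $p_j$ with $\partial_{x_i}$, $\partial_{y_i}$, $j\sum_i y_i\partial_{x_i}^j$.
\end{theorem}

Neither proof uses a shuffle theorem. So the two theorems also give a short new derivation of the combinatorial formula for the character of $DR_m$ from Haiman's results.

\subsection{The Lefschetz property and positivity}
The definition of $R_L$ treats $q$ and $t$ very differently. Nevertheless the symmetry between the two sets of variables in Haiman's ring persists for all lines. Write $R_L(a,b)=R_L^{|\lambda|-a,\,b}$ for the component of bidegree $q^at^b$.

\begin{theorem}[Thm.~\ref{thm:HL}]\label{thm:C}
For every line $L$ and all $a\ge b$, multiplication by $p_1^{\,a-b}$ is an isomorphism $R_L(a,b)\to R_L(b,a)$. Consequently $R_L$ is a polynomial representation of $\GL_2$ commuting with $S_m$, and $\mathfrak{sl}_2$ acts on each pair of operators $x_i,y_i$ by the standard representation.
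\end{theorem}

\begin{corollary}[Cor.~\ref{cor:pos}]\label{cor:D}
Expand $\hik_L=\sum c^L_{\nu;a,b}\,s_\nu(X)\,s_{(a,b)}(q,t)$. Then $c^L_{\nu;a,b}\ge0$. Suppose that $L'$ is another line with the same $m$ and that $\lambda\subseteq\lambda'$, and put $N=|\lambda'|-|\lambda|$. Then $c^{L'}_{\nu;a+N,b}\ge c^L_{\nu;a,b}$, and $\hik_{L'}-q^N\hik_L$ is Schur positive in $X$.
\end{corollary}

Positivity and monotonicity of these kinds were conjectured by Bergeron \cite{Ber} for rectangles. Positivity for $\nu=(m)$ and arbitrary lines was conjectured by Bergeron and Mazin \cite{BM}. A specialization gives the monotonicity of rational $q$-Catalan numbers conjectured by Armstrong \cite{Arm}.

\subsection{Earlier work}
For coprime $m,n$, Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS} proposed filtering the finite-dimensional Cherednik module by the powers of $\fa$. Ma \cite{Ma} computed bigraded characters of this module using Hodge theory. Its realizations in \cite{OY,GSiV} and Kivinen's theorem on opposite filtrations \cite{Kiv} give a geometric approach. So for coprime slopes, the existence of some module with the right character and symmetry can be extracted from the literature. For arbitrary lines, positivity in $(q,t)$ of the hook components follows from link homology \cite{CGHM,GHM}. As far as we know, the monomial model is new for every slope, as are Theorem \ref{thm:C} and the full Corollary \ref{cor:D} for general lines. Bergeron \cite{Ber2} has proposed different, conjectural modules. We do not compare $R_L$ with those, or with the modules over quantized Gieseker varieties in the conjecture of \cite{GSV}.

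Our proof takes place on the variety of ideals containing a fixed monomial ideal in two variables. These varieties appear in Cherednik's work on instanton slices \cite{Che}. The link between the cells of Ellingsrud and Str\o mme \cite{ES} and $\dinv$ goes back to \cite{LW,GM}. The description of the cohomology of a Hilbert scheme as an associated graded ring is due to Lehn--Sorger and Vasserot \cite{LS,Vas}, and our degree estimate is an analogue of one of Kerov and Olshanski \cite{KO}. The proof of Theorem \ref{thm:B} starts from the deformation argument of Feigin and Loktev \cite{FL}. Carlsson and Oblomkov \cite{CO} gave a different geometric derivation of the character of $DR_m$.

\subsection{Structure of the paper}
In \S\ref{sec:comb} we encode semistandard parking functions as partitions and express $\dinv$ through arms and legs. In \S\ref{sec:hilb} we identify $R_L$ with the cohomology of a paved subvariety of a Hilbert scheme and prove Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in \S\ref{sec:harm}. In \S\ref{sec:HL} we compare an arbitrary line with a large staircase by letting points collide, and deduce Theorem \ref{thm:C} and Corollary \ref{cor:D}.

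\section{Semistandard parking functions under a line}\label{sec:comb}

\subsection{Paths and statistics}\label{ssec:paths}
Consider lattice paths with south and east steps from $(0,m)$ to $(\lfloor c\rfloor,0)$ that stay weakly below $L$. Such a path has one south step from $(a_i,i)$ to $(a_i,i-1)$ for each $1\le i\le m$, and it is determined by the partition $a=(a_1,\dots,a_m)\subseteq\lambda$. We put
\[
\area(a)=|\lambda|-|a|,\qquad
\dinv(a)=\#\Big\{\text{boxes of }a:\ \frac{\arm}{\leg+1}<s<\frac{\arm+1}{\leg}\Big\}.
\]
Arms are measured along the rows $a_i$, and a fraction with denominator zero is $+\infty$. The \emph{level} of the $i$-th south step is $\ell_i=a_i+si$.

\begin{definition}
A \emph{semistandard parking function} under $L$ is a path $a$ together with positive integers $\Upsilon_1,\dots,\Upsilon_m$ such that $\Upsilon_i\ge\Upsilon_{i+1}$ whenever $a_i=a_{i+1}$. We set
\[
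\inv(a,\Upsilon)=\#\{(i,j):0<\ell_j-\ell_i<s,\ \Upsilon_i<\Upsilon_j\},\qquad
\dinv(a,\Upsilon)=\dinv(a)-\inv(a,\Upsilon),
\]
and
\[
\hik_L(X;q,t)=\sum_{(a,\Upsilon)}q^{\area(a)}\,t^{\dinv(a,\Upsilon)}X_{\Upsilon_1}\cdots X_{\Upsilon_m}.
\]
\end{definition}

For $L=L_{m,n}$ with $m,n$ coprime, this is the statistic of \cite{GSV} in the form given in their Appendix A. Thus $\hik_L$ is the Hikita polynomial, and its restriction to $r$ variables is $C^{(r)}_{(m,n)}$.

For a general line and a fixed path, $\sum_\Upsilon t^{-\inv}X^\Upsilon$ is the LLT polynomial of the runs of south steps, with parameter $t^{-1}$. So $\omega\hik_L$ is the combinatorial side of \cite[Theorem 5.5.1]{BHMPS}, with $q$ and $t$ exchanged. That theorem equates it with an elliptic Hall algebra expression that is symmetric in $q,t$. Hence
\begin{equation}\label{eq:sym}
\hik_L(X;q,t)=\hik_L(X;t,q).
\end{equation}
We use \eqref{eq:sym} only in \S\ref{ssec:HLproof}.

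\subsection{Colored partitions}
Fix $r\ge1$ and a weak composition $\bw=(w_0,\dots,w_{r-1})$ of $m$. For a partition $e=(e_1\ge e_2\ge\cdots)$, padded with infinitely many zeros, write
\[
e_i=ra_i+\kappa_i,\qquad 0\le\kappa_i<r.
\]
We call $\kappa_i$ the \emph{color} of row $i$. Let $E_k$ be the finite set of partitions with $\sum a_i=k$ that have exactly $w_\kappa$ rows of color $\kappa$ for every $\kappa\ge1$. This set does not depend on $w_0$. Put
\[
E_k^L=\{e\in E_k:\ a_i\le\lambda_i\text{ for }i\le m,\ \ e_i=0\text{ for }i>m\}.
\]
Setting $\Upsilon_i=\kappa_i+1$ identifies $E_k^L$ with the semistandard parking functions of weight $\bw$ and area $|\lambda|-k$.

For an irrational $\sigma>0$, define the following count of boxes of $e$:
\begin{equation}\label{eq:d}
d_\sigma(e)=\#\Big\{r\mid \arm+1,\ \ \frac{\arm+1}{r}<\sigma\leg\Big\}+\#\Big\{r\mid\arm,\ \ \frac{\arm}{r}>\sigma(\leg+1)\Big\}.
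\end{equation}
For $l\ge0$, a box in row $i$ has $\leg\ge l$ if and only if $e_i-e_{i+l}\le\arm$. Writing $\arm+1=rb$ in the first term and $\arm=rb$ in the second, we get
\begin{equation}\label{eq:d2}
d_\sigma(e)=\#\{(i,b):1\le b\le a_i,\ e_i-e_{i+\lceil b/\sigma\rceil}<rb\}+\#\{(i,b):b\ge1,\ e_i-e_{i+\lfloor b/\sigma\rfloor}>rb\}.
\end{equation}

\begin{lemma}\label{lem:dinv}
For $e\in E^L_k$ we have $d_s(e)=k-\dinv(a,\Upsilon)$.
\end{lemma}

\begin{proof}
For $r=1$, \eqref{eq:d} counts the boxes of $a$ that do not contribute to $\dinv(a)$. So \eqref{eq:d2}, with $a$ in place of $e$ and $r=1$, equals $k-\dinv(a)$.

Now $e_i-e_j<rb$ holds if and only if either $a_i-a_j<b$, or $a_i-a_j=b$ and $\kappa_i<\kappa_j$. The inequality $e_i-e_j>rb$ is similar. Hence $d_s(e)-(k-\dinv(a))$ counts the pairs $i<j$ with $b:=a_i-a_j\ge1$ for which
\[
j-i=\lceil b/s\rceil\text{ and }\kappa_i<\kappa_j,\qquad\text{or}\qquad j-i=\lfloor b/s\rfloor\text{ and }\kappa_i>\kappa_j.
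\]
Since $\ell_j-\ell_i=s(j-i)-b$, the two conditions on $j-i$ say that $0<\ell_j-\ell_i<s$ and that $0<\ell_i-\ell_j<s$, respectively. Either of these inequalities forces $b\ge1$.

So we are counting pairs of rows whose levels differ by less than $s$, and in which the row of higher level has the larger color. That row has nonzero color, so its index is at most $m$ and its level is at most $c$. Rows of index greater than $m$ have level greater than $c$, so they do not occur. The count is therefore $\inv(a,\Upsilon)$.
\end{proof}

For $e\in E_k$ and $\sigma>k$, the number $d_\sigma(e)$ does not depend on $\sigma$. Call it $d_\infty(e)$.

\begin{lemma}\label{lem:count}
We have
\begin{equation}\label{eq:series}
\sum_k\sum_{e\in E_k}T^kt^{k-d_\infty(e)}=\prod_{j\ge1}\frac1{1-tT^j}\ \prod_{\kappa\ge1}\prod_{j=1}^{w_\kappa}\frac1{1-T^j}.
\end{equation}
\end{lemma}

\begin{proof}
For $\sigma>k$ the second term of \eqref{eq:d2} vanishes, and the first gives
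\[
k-d_\infty(e)=\sum_i\lfloor(e_i-e_{i+1})/r\rfloor .
\]
Write $e=e^0+r\nu$, where $\nu$ is a partition and the consecutive parts of $e^0$ differ by less than $r$. This decomposition is unique, $e^0$ has the same colors as $e$, and the sum above is $\nu_1$. So the left side of \eqref{eq:series} is $G(T)\prod_j(1-tT^j)^{-1}$ for some series $G$ independent of $t$.

To find $G$, set $t=1$. An element of $\bigsqcup_k E_k$ amounts to one arbitrary partition for the color $0$, and one partition with at most $w_\kappa$ parts for each color $\kappa\ge1$. This gives the stated $G$.
\end{proof}

\subsection{Operators on $R_L$}
The derivation $\theta_i=x_i\partial_{x_i}$ acts on $P_L$ and sends $\fa^h$ into $\fa^{h-1}$. Let $y_i:R_L^{k,h}\to R_L^{k,h-1}$ be the induced map. We also have the multiplication maps $x_i:R_L^{k,h}\to R_L^{k+1,h}$ and $p_j:R_L^{k,h}\to R_L^{k+j,h+1}$.

\begin{proposition}\label{prop:ops}
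The operators $x_i,y_i$ make $R_L$ an $S_m$-equivariant $DR_m$-module. Moreover $[p_1,x_i]=0$ and $[y_i,p_1]=x_i$.
\end{proposition}

\begin{proof}
It suffices to work in $\gr_\fa\C[x]=(\C[x]/\fa)[p_1,\dots,p_m]$. There $y_i$ is the $\C[x]/\fa$-linear derivation $\sum_j jx_i^j\,\partial/\partial p_j$. This gives all the commutation relations.

For $(a,b)\ne(0,0)$, each coefficient of the operator $\sum_ix_i^ay_i^b$ is a multiple of a power sum of positive degree in the $x_i$, so it vanishes in $\C[x]/\fa$. The polynomials $\sum_ix_i^ay_i^b$ generate the diagonal invariants by Weyl's theorem.
\end{proof}

\section{Hilbert schemes and the character of $R_L$}\label{sec:hilb}

\subsection{An affine paving}
Let the group $\mu_r$ of $r$-th roots of unity act on $\C[z,v]$ by scaling $z$. We say that $z^jv^i$ has \emph{class} $j\bmod r$. Let $M_k$ be the variety of $\mu_r$-stable ideals $I$ such that, for $0\le\rho<r$, the class $\rho$ part of $\C[z,v]/I$ has dimension $k+\sum_{\kappa>\rho}w_\kappa$. These parts form vector bundles $B_\rho$ on $M_k$.

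The variety $M_k$ is a union of components of the $\mu_r$-fixed locus in a Hilbert scheme of points of $\C^2$, so it is smooth. Let $X_k\subseteq M_k$ be the projective subvariety of ideals supported at the origin.

For a partition $e$, let $I_e$ be the ideal spanned by the monomials $z^{j-1}v^{i-1}$ with $j>e_i$. The monomials of class $\rho$ in row $i$ that lie outside $I_e$ are the
\begin{equation}\label{eq:row}
z^{\rho+ru}v^{i-1},\qquad 0\le u<a_i+[\kappa_i>\rho],
\end{equation}
where the bracket is $1$ if the condition holds and $0$ otherwise. So the monomial ideals in $M_k$ are the $I_e$ with $e\in E_k$. Define
\[
J_L=\operatorname{span}\{z^{j-1}v^{i-1}:\ \lfloor j/r\rfloor+si>c\},\qquad X_k^L=\{I\in M_k:\ I\supseteq J_L\}.
\]
Then $X_k^L$ is closed in $X_k$, and it contains $I_e$ if and only if $e\in E_k^L$.

\begin{proposition}\label{prop:paving}
For each irrational $\sigma>0$, the variety $X_k$ is paved by torus-stable affine cells of dimensions $d_\sigma(e)$, $e\in E_k$. For $\sigma=s$, the subvariety $X_k^L$ is the union of the cells indexed by $E_k^L$.
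\end{proposition}

\begin{proof}
Give $z$ weight $1/r$ and $v$ weight $\sigma$. Choose a one-parameter subgroup of the torus $(\C^\times)^2$ whose weights approximate this ratio closely, and which expands the plane. An ideal has a limit under this flow exactly when it is supported at the origin. The limit is then the ideal $\mathrm{in}(I)$ of lowest weight terms. By Bia\l ynicki-Birula's theorem \cite{BB} applied to the smooth variety $M_k$, the sets $\{I\in X_k:\mathrm{in}(I)=I_e\}$ are affine spaces, and they pave the projective variety $X_k$.

The tangent space to the Hilbert scheme at $I_e$ is $\mathrm{Hom}(I_e,\C[z,v]/I_e)$. It has two homogeneous basis vectors for each box of $e$, of bidegrees $(-\arm-1,\leg)$ and $(\arm,-\leg-1)$ \cite{ES}. The tangent space to the cell is spanned by those that preserve the class and raise the weight. Their number is \eqref{eq:d}.

Now let $\sigma=s$. If $I\supseteq J_L$, then $\mathrm{in}(I)\supseteq J_L$. Conversely, suppose $\mathrm{in}(I)\supseteq J_L$. Within each class, $J_L$ is spanned by all the monomials whose weight exceeds some threshold. Since $I$ is $\mu_r$-stable, each monomial of $J_L$ is congruent modulo $I$ to a combination of monomials of the same class and higher weight, and these lie in $J_L$. As $I$ contains all monomials of large weight, descending induction gives $I\supseteq J_L$.
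\end{proof}

\subsection{A filtration on functions}
We now use a different one-dimensional torus, namely $\C^\times$ scaling $z$ and fixing $v$. A fixed ideal has the form $\bigoplus_jz^jI_j$ with $I_j\subseteq\C[v]$. If it is supported at the origin, it is monomial. So the fixed point set of $X_k$ is $E_k$, and that of $X_k^L$ is $E_k^L$.

All cohomology has complex coefficients. Let $\epsilon\in H^2_{\C^\times}(pt)$ be the weight of $z^r$. Let $Y$ be $X_k$ or $X_k^L$. By Proposition \ref{prop:paving}, $H^*_{\C^\times}(Y)$ is free over $\C[\epsilon]$, with quotient $H^*(Y)$. Restricting to the fixed points and setting $\epsilon=1$ embeds $H^{2d}_{\C^\times}(Y)$ in the space of functions on the fixed point set. Call the image $F^d(Y)$.

By the localization theorem, this is an increasing, exhaustive and multiplicative filtration, with
\begin{equation}\label{eq:grF}
F^d(Y)/F^{d-1}(Y)\cong H^{2d}(Y).
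\end{equation}
Since $X_k^L$ is a closed union of cells, restriction from $X_k$ is surjective in cohomology, and hence in equivariant cohomology. Therefore
\begin{equation}\label{eq:strict}
F^d(X_k^L)=F^d(X_k)\big|_{E_k^L}.
\end{equation}

Twist $B_\rho$ by the character that cancels the weight of $z^\rho$. By \eqref{eq:row}, the equivariant class $j!\ch_j(B_\rho)$ gives the function
\[
\beta_{j,\rho}(e)=\sum_i\ \sum_{0\le u<a_i+[\kappa_i>\rho]}u^j\quad\in F^j(X_k).
\]
We have $\beta_{j,r-1}=\sum_i\sum_{u<a_i}u^j$, and $\beta_{j,\kappa-1}-\beta_{j,\kappa}=\sum_{\kappa_i=\kappa}a_i^j$ for $\kappa\ge1$. So the following functions are linear combinations of the $\beta_{j,\rho}$ with $j\le d$, with coefficients independent of $k$:
\begin{enumerate}
\item[(a)] $\sum_i K(a_i)$, where $K$ is a polynomial of degree at most $d+1$ with $K(0)=0$;
\item[(b)] $\sum_{\kappa_i=\kappa}K(a_i)$, where $\kappa\ge1$ and $K$ is a polynomial of degree at most $d$.
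\end{enumerate}
The gain of one degree in (a) is what will produce the powers of $\fa$.

\subsection{Symmetric polynomials as tautological classes}
Take infinitely many variables of color $0$, and $w_\kappa$ variables of color $\kappa$ for each $\kappa\ge1$. Let $A=\bigoplus A_k$ be the graded ring of functions that are symmetric in the variables of each color. It is freely generated by
\begin{itemize}
\item the power sums $p_j$, $j\ge1$, in all the variables, and
\item the power sums $p_{\kappa,j}$, $1\le j\le w_\kappa$, in the variables of color $\kappa\ge1$.
\end{itemize}
Let $A^{k,h}$ be spanned by the monomials in these generators that have degree $k$ and exactly $h$ factors of the first kind. Let $\fb=(p_1,p_2,\dots)\subset A$. Then $\gr_\fb A=\bigoplus A^{k,h}$, and the series $\sum\dim A^{k,h}\,T^kt^h$ is the right side of \eqref{eq:series}.

To $e\in E_k$ attach a monomial $x^a$ in which a variable of color $\kappa_i$ has exponent $a_i$, for each $i$. It is unique up to permutations preserving the colors. For $f\in A$ put
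\[
\widetilde f(e)=f(\partial)\,x^a\big|_{x=1}.
\]
If $f\in A_k$, this is $\prod a_i!$ times the coefficient of $x^a$ in $f$. So $f\mapsto\widetilde f$ is an isomorphism from $A_k$ to the space of functions on $E_k$.

We need an estimate for falling factorials $(a)_j=a(a-1)\cdots(a-j+1)$. Let $\mathcal B$ be a finite set with positive integers $j_b$, $b\in\mathcal B$, and put $j(D)=\sum_{b\in D}j_b$. Define the cumulants $K_D(a)$, for nonempty $D\subseteq\mathcal B$, by
\begin{equation}\label{eq:cum}
(a)_{j(D)}=\sum_{\pi}\prod_{D'\in\pi}K_{D'}(a),
\end{equation}
where $\pi$ runs over the set partitions of $D$.

\begin{lemma}\label{lem:cum}
$K_D$ is a polynomial of degree at most $j(D)-|D|+1$, and $K_D(0)=0$.
\end{lemma}

\begin{proof}
The vanishing at $0$ follows from \eqref{eq:cum} by induction. For the degree, introduce formal variables $\tau_b$ and write
\[
\exp\Big(\sum_b\tau_b\partial_x^{j_b}\Big)x^a=x^ae^{\mathcal K}.
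\]
By \eqref{eq:cum}, the coefficient of $\tau_D=\prod_{b\in D}\tau_b$ in $\mathcal K$ is $K_D(a)x^{-j(D)}$. Differentiating gives
\[
\partial\mathcal K/\partial\tau_b=(\partial_x+W)^{j_b}\cdot1,\qquad W=a/x+\partial_x\mathcal K .
\]
The right side is a sum of products of at most $j_b$ factors, each of which is an $x$-derivative of $W$ of some order $\geq 0$.

Fix $b\in D$. By induction, the coefficient of $\tau_{D'}$ in $W$ has degree at most $j(D')-|D'|+1$ in $a$, for every $D'\subseteq D\setminus\{b\}$. This includes $D'=\emptyset$. So the coefficient of $\tau_{D\setminus\{b\}}$ on the right has degree at most $(j(D)-j_b)-(|D|-1)+j_b$, as required.
\end{proof}

\begin{proposition}\label{prop:taut}
Let $g\in A^{k_0,h_0}$ be a monomial in the generators other than $p_1$, and let $d=k_0-h_0$.
\begin{enumerate}
\item For every $k$, the function $\widetilde g$ on $E_k$ lies in $F^d(X_k)$. Its class in $H^{2d}(X_k)$ is a polynomial $\Phi_g$ in the classes $\ch_j(B_\rho)$, $j\ge1$, and this polynomial does not depend on $k$.
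\item If $k<k_0$, then $\Phi_g=0$ in $H^{2d}(X_k)$. If $k=k_0+u$ with $u\geq0$, then $\widetilde{p_1^ug}=u!\,\widetilde g$ on $E_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $g=\prod_{b\in\mathcal B}\sum_{i\in S_b}x_i^{j_b}$, where each $S_b$ is either the set of all variables or the set of variables of one color $\kappa\ge1$. Sum over the maps $\varphi$ with $\varphi(b)\in S_b$ and apply \eqref{eq:cum}. This gives
\[
\widetilde g(e)=\sum_\varphi\prod_i(a_i)_{j(\varphi^{-1}(i))}=\sum_\pi\prod_{D\in\pi}\ \sum_{i\in S_D}K_D(a_i),\qquad S_D=\bigcap_{b\in D}S_b,
\]
where $\pi$ runs over the set partitions of $\mathcal B$.

For a block $D$, let $h_D$ be the number of its factors of the first kind, and put $d_D=j(D)-h_D$. Then $\sum_{D\in\pi} d_D=d$. Also $d_D\ge1$, because $p_1$ does not occur. There are two cases.
\begin{itemize}
\item If $h_D=|D|$, then $\deg K_D\le d_D+1$ by Lemma \ref{lem:cum}, and the sum over $S_D$ has type (a).
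\item If $h_D<|D|$, then $\deg K_D\le d_D$, and the sum is zero or has type (b).
\end{itemize}
In both cases the sum is a linear combination of the $\beta_{j,\rho}$ with $j\le d_D$. Hence $\widetilde g\in F^d(X_k)$. Modulo $F^{d-1}(X_k)$, only the terms with $j=d_D\geq1$ contribute. This proves (1).

For (2), the polynomial $G=g(\partial)x^a$ is zero if $k<k_0$. If $k=k_0+u$, it is homogeneous of degree $u$, and so $p_1(\partial)^uG=u!\,G(1,1,\dots)$.
\end{proof}

\subsection{The character}
Let $S_\bw=S_{w_0}\times\dots\times S_{w_{r-1}}\subseteq S_m$. Setting all but $w_0$ of the variables of color $0$ equal to zero defines a surjection $A\to P_L^{S_\bw}$. By averaging over $S_\bw$, it maps $\fb^h$ onto $(\fa^hP_L)^{S_\bw}$. So it induces surjections $A^{k,h}\to(R_L^{k,h})^{S_\bw}$.

\begin{theorem}\label{thm:char}
The map $f\mapsto\widetilde f$ induces isomorphisms
\[
A^{k,h}\cong H^{2(k-h)}(X_k),\qquad (R_L^{k,h})^{S_\bw}\cong H^{2(k-h)}(X_k^L),
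\]
compatible with the surjection above and with restriction to $X_k^L$. Consequently $R_L$ has bigraded Frobenius character $\hik_L(X;q,t)$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:taut}, the isomorphism $f\mapsto\widetilde f$ sends $\fb^h\cap A_k$ into $F^{k-h}(X_k)$. Apply Proposition \ref{prop:paving} with $\sigma>k$, and Lemma \ref{lem:count}. They give $\dim H^{2(k-h)}(X_k)=\dim A^{k,h}$ for all $h$. By \eqref{eq:grF}, the spaces $\fb^h\cap A_k$ and $F^{k-h}(X_k)$ therefore have equal dimension, and so they correspond to each other. This gives the first isomorphism.

The kernel of $A_k\to P_L^{S_\bw}$ is spanned by the orbit sums of the monomials attached to $E_k\setminus E_k^L$. So under $f\mapsto\widetilde f$, this map is restriction of functions to $E_k^L$. By \eqref{eq:strict}, the degree $k$ part of $(\fa^hP_L)^{S_\bw}$ corresponds to $F^{k-h}(X^L_k)$. This gives the second isomorphism.

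Finally, apply Proposition \ref{prop:paving} with $\sigma=s$, and Lemma \ref{lem:dinv}. They show that $\dim H^{2(k-h)}(X_k^L)$ is the number of semistandard parking functions of weight $\bw$ with $\area=|\lambda|-k$ and $\dinv=h$. The dimension of the $S_\bw$-invariants of a representation is the coefficient of $X^\bw$ in its Frobenius character. Since $r$ and $\bw$ are arbitrary, the character formula follows.
\end{proof}

The statement about $\GL_r$ in Theorem \ref{thm:A} follows by Schur--Weyl duality.

\section{Diagonal harmonics}\label{sec:harm}

In this section $L=L_{m,m}$, so that $\lambda=(m-1,\dots,1,0)$. The space $DH_m\subset\C[x,y]$ consists of the polynomials killed by all $S_m$-invariant constant coefficient differential operators without constant term. It is dual to $DR_m$ under the pairing $\langle f,g\rangle=f(\partial)g|_0$. Let $\Delta=\prod_{i<j}(x_i-x_j)$. We use two theorems of Haiman \cite{Hai}.
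\begin{enumerate}
\item[(H1)] $\dim DR_m=(m+1)^{m-1}$.
\item[(H2)] $DH_m$ is generated from $\Delta$ by the commuting operators $\partial_{x_i}$ and $\mathsf E_j=\sum_iy_i\partial_{x_i}^j$, $j\ge1$.
\end{enumerate}

\begin{theorem}\label{thm:harm}
There is an $S_m$-isomorphism $R_L\cong DH_m\otimes\sgn$ taking $R_L(a,b)$ to the part of bidegree $(a,b)$ in $(x,y)$. It identifies $x_i$, $y_i$, $p_j$ with $\partial_{x_i}$, $\partial_{y_i}$, $j\mathsf E_j$.
\end{theorem}

\begin{proof}
Under the pairing above, the dual of $P_L$ is the span $Q\subset\C[x]$ of the parking function monomials. It has dimension $(m+1)^{m-1}$. The transpose of $x_i$ is $\partial_i$, and the transpose of $\theta_i$ is $\theta_i$.

We first follow \cite{FL}. The operators $\theta_i$ separate the monomials of $\Delta$, and every parking function monomial divides one of these. So $Q$ is exhausted by the subspaces
\[
Q_{\le h}=\operatorname{span}\{\theta^\beta\partial^\alpha\Delta:\ |\beta|\le h\}.
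\]
Since $[\partial_i,\theta_i]=\partial_i$, the symbols $\xi_i$ of $\partial_i$ and $\eta_i$ of $\theta_i$ commute. Thus $\gr Q$ is a cyclic $\C[\xi,\eta]$-module.

The polynomial $\sum_i\theta_i^b\partial_i^a\Delta$ is alternating. By degree, it is zero if $a>0$, and a multiple of $\Delta$ if $a=0$. So $\sum_i\xi_i^a\eta_i^b$ acts by zero on $\gr Q$ for $(a,b)\neq(0,0)$. We obtain a surjection $DR_m\otimes\sgn\to\gr Q$, which is an isomorphism by (H1).

Next we compare this filtration with the powers of $\fa$. We have $p_j(\partial)\Delta=0$ and $[p_j(\partial),\theta_i]=j\partial_i^j$. So $p_j(\partial)$ maps $Q_{\le h}$ into $Q_{\le h-1}$, and the induced operator on $DR_m$ is $j\sum_i\xi_i^j\partial_{\eta_i}$. This is the transpose of $j\mathsf E_j$.

By (H2), every harmonic polynomial of positive $y$-degree lies in $\sum_j\mathsf E_jDH_m$. So no nonzero element of $DR_m$ of positive $\eta$-degree is killed by all these transposes. By induction, an element of $Q_{\le h}\setminus Q_{\le h-1}$ is killed by every product of $h+1$ operators $p_j(\partial)$, but not by every product of $h$ of them. Hence $Q_{\le h}$ is the annihilator of $\fa^{h+1}P_L$, and $\gr Q$ is the graded dual of $R_L$.

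The element $\theta^\beta\partial^\alpha\Delta$ has degree $k=|\lambda|-|\alpha|$, so the bidegrees are as stated. Dualizing the isomorphism $DR_m\otimes\sgn\cong\gr Q$ proves the theorem.
\end{proof}

The operator $\mathsf E_1$ belongs to the natural action of $\mathfrak{sl}_2$ on $DH_m$. So we have the following case of Theorem \ref{thm:C}.

\begin{corollary}\label{cor:stair}
For $L=L_{m,m}$ and $a\ge b$, the map $p_1^{\,a-b}:R_L(a,b)\to R_L(b,a)$ is an isomorphism.
\end{corollary}

\section{The hard Lefschetz theorem}\label{sec:HL}

\subsection{Adding points}
Let $L$ be arbitrary again. Choose $M\ge m$ with $\lambda_i\le M-i$ for all $i\le m$, and put
\[
L^+=L_{M,M},\qquad N=\binom M2-|\lambda|.
\]
For $L^+$ we use the composition $\bw^+$ obtained from $\bw$ by increasing $w_0$ by $M-m$. The ring $A$ and the varieties $X_k$ are the same for $\bw$ and $\bw^+$.

Let $V_L^{k,h}\subseteq(A^{k,h})^*$ be the dual of the quotient $(R_L^{k,h})^{S_\bw}$, and define $V_{L^+}^{k,h}$ in the same way using $\bw^+$. The ring $A$ has the basis $p_1^ug$, where $g$ is a monomial in the other generators. Write the dual basis as $\gamma^ug^\vee/u!$, with $\gamma$ a formal variable. Then the transpose of multiplication by $p_1$ is $\partial/\partial\gamma$.

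\begin{proposition}\label{prop:collide}
We have $\gamma^N\,V_L^{k,h}\subseteq V_{L^+}^{k+N,\,h+N}$.
\end{proposition}

\begin{proof}
Let $d=k-h$. By Theorem \ref{thm:char}, $V_L^{k,h}$ is the image of $H_{2d}(X_k^L)$. This homology is spanned by the classes of $d$-dimensional subvarieties $Y$, because $X_k^L$ is paved. By Proposition \ref{prop:taut}, the image of $[Y]$ is
\begin{equation}\label{eq:cycle}
\sum_g\Big(\int_Y\Phi_g\Big)\,\gamma^{\,k-\deg g}\,g^\vee .
\end{equation}
Here $g$ runs over all monomials in the generators other than $p_1$ with $k_0-h_0=d$. The terms with $\deg g>k$ vanish. It therefore suffices to find a $d$-cycle $Y_0$ on $X_{k+N}^{L^+}$ on which every polynomial in the $\ch_j(B_\rho)$, $j\ge1$, has the same integral as on $Y$.

Put $x=z^r$, and set $\lambda_i=0$ for $i>m$. The monomials $x^uv^{i-1}$ with $\lambda_i\le u<M-i$ are $N$ in number. Choose $N$ points of the $(x,v)$-plane, all with $x\ne0$, on which these monomials are linearly independent. Let $Z$ be their preimage in the $(z,v)$-plane, a union of $N$ free $\mu_r$-orbits, and let $I_Z$ be its ideal.

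The map $I\mapsto I\cap I_Z$ embeds $Y$ in $M_{k+N}$. Call the image $Y_1$. Each $B_\rho$ pulls back to $B_\rho\oplus\mathcal O^{N}$, so the integrals over $Y_1$ and $Y$ agree. All ideals in $Y_1$ contain $J'=J_L\cap I_Z$.

We claim that the monomials outside $J_{L^+}$ span
\[
\C[z,v]/J'=\C[z,v]/J_L\ \oplus\ \C[Z].
\]
They include the monomials outside $J_L$, which map onto the first summand. They also include the products of our $N$ monomials with $z^{r-1}$, and with $z^\rho x$ for $0\le\rho<r-1$. These products lie in $J_L$, and they span $\C[Z]$. This proves the claim.

Give $z$ degree $1$ and $v$ degree $r$. Within each class, the monomials outside $J_{L^+}$ are exactly those of degree at most some bound. So by the claim, every monomial of $J_{L^+}$ is the top degree term of an element of $J'$.

Now contract the plane by $(z,v)\mapsto(\tau z,\tau^rv)$, and let $Y_\tau$ be the image of $Y_1$. The Hilbert--Chow morphism is proper, so the closure of this family in $M_{k+N}\times\C$ is proper over $\C$. Its fiber over $\tau=0$ is a cycle $Y_0$ homologous to $Y_1$ in $M_{k+N}$. Every ideal in $Y_0$ contains the top degree terms of the elements of $J'$, and hence contains $J_{L^+}$. So $Y_0$ lies on $X_{k+N}^{L^+}$, as required.
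\end{proof}

\subsection{The Lefschetz isomorphisms}\label{ssec:HLproof}

\begin{theorem}\label{thm:HL}
For every line $L$ and all $a\ge b$, the map $p_1^{\,a-b}:R_L(a,b)\to R_L(b,a)$ is an isomorphism. The operator $p_1$ extends to an action of $\mathfrak{sl}_2$ commuting with $S_m$, which integrates to a polynomial representation of $\GL_2$ with character given by the bigrading. For each $i$, the span of the operators $x_i,y_i$ is zero or is the standard representation of $\mathfrak{sl}_2$.
\end{theorem}

\begin{proof}
Take $r=m$ and $\bw=(1,\dots,1)$, so that $V_L^{k,h}$ is the dual of $R_L^{k,h}$. Put $k=|\lambda|-b$ and $h=a$. Then $R_L^{k,h}=R_L(b,a)$, and
\[
j:=a-b=k+h-|\lambda|.
\]

Let $0\ne f\in V_L^{k,h}$. By Proposition \ref{prop:collide}, $\gamma^Nf$ is a nonzero element of $V_{L^+}^{k+N,h+N}$. We have
\[
(k+N)+(h+N)-\binom M2=j+N .
\]
Corollary \ref{cor:stair}, restricted to $S_{\bw^+}$-invariants and dualized, says that $(\partial/\partial\gamma)^{j+N}$ is injective on $V_{L^+}^{k+N,h+N}$. Hence $\gamma^Nf$ has degree at least $j+N$ in $\gamma$. So $f$ has degree at least $j$, and $(\partial/\partial\gamma)^jf\ne0$.

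Dually, $p_1^{\,j}:R_L(a,b)\to R_L(b,a)$ is surjective. By Theorem \ref{thm:char} and \eqref{eq:sym}, the two spaces have the same dimension. So the map is an isomorphism.

Let $\mathsf h$ act on $R_L(a,b)$ by $b-a$, and let $\mathsf e=p_1$. By the isomorphisms just proved, there is a unique operator $\mathsf f$ completing these to an $\mathfrak{sl}_2$-triple. By uniqueness, $\mathsf f$ commutes with $S_m$ and preserves $a+b$. Since $a,b\ge0$, the action integrates to a polynomial representation of $\GL_2$ with the stated character.

Finally, consider the finite-dimensional $\mathfrak{sl}_2$-module $\mathrm{End}(R_L)$. The operators $x_i$ and $y_i$ have weights $1$ and $-1$. By Proposition \ref{prop:ops}, $[\mathsf e,x_i]=0$ and $[\mathsf e,y_i]=-x_i$. So $y_i+[\mathsf f,x_i]$ has weight $-1$ and is killed by $\mathsf e$, which forces it to vanish. Thus $x_i$ is a highest weight vector of weight $1$, and $y_i=-[\mathsf f,x_i]$.
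\end{proof}

\subsection{Positivity and monotonicity}

\begin{corollary}\label{cor:pos}
The coefficient $c^L_{\nu;a,b}$ of $s_\nu(X)s_{(a,b)}(q,t)$ in $\hik_L$ is the multiplicity of the irreducible $S_m$-module $S^\nu$ in the component of $R_L/p_1R_L$ of bidegree $q^at^b$. In particular it is nonnegative.

Let $L'$ be another line with the same $m$, whose partition $\lambda'$ contains $\lambda$, and put $N=|\lambda'|-|\lambda|$. Then $c^{L'}_{\nu;a+N,b}\ge c^L_{\nu;a,b}$, and $\hik_{L'}-q^N\hik_L$ is Schur positive in $X$.
\end{corollary}

\begin{proof}
On the irreducible $\GL_2$-module with character $s_{(a,b)}(q,t)$, the cokernel of $\mathsf e$ is a line of bidegree $q^at^b$. This gives the first statement, by Theorems \ref{thm:char} and \ref{thm:HL}.

The quotient map $P_{L'}\to P_L$ induces a surjection $R_{L'}\to R_L$ of $S_m$-algebras. It preserves $(k,h)$, so it sends $R_{L'}(a+N,b)$ onto $R_L(a,b)$. This proves the last assertion. Passing to the quotients by $p_1$ proves the inequality.
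\end{proof}

\begin{corollary}
Let $n<n'$ both be coprime to $m$. Then
\[
\frac1{[m+n']_q}\begin{bmatrix}m+n'\\ m\end{bmatrix}_q-\frac1{[m+n]_q}\begin{bmatrix}m+n\\ m\end{bmatrix}_q
\]
has nonnegative coefficients, where $[j]_q=1+q+\dots+q^{j-1}$.
\end{corollary}

\begin{proof}
For $L=L_{m,n}$, the rational shuffle theorem \cite{GN,Mel} gives
\[
\frac1{[m+n]_q}\begin{bmatrix}m+n\\ m\end{bmatrix}_q=\sum_{a\subseteq\lambda}q^{|\lambda|-\area(a)+\dinv(a)}.
\]
By Theorem \ref{thm:char}, the right side equals $\sum_{k,h}q^{k+h}\dim(R_L^{k,h})^{S_m}$. Now use the surjection $R_{L_{m,n'}}\to R_{L_{m,n}}$, which preserves $(k,h)$.
\end{proof}

\end{document}
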